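\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ov}[1]{\overline{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Galois Orbits of Torsion Values]{Galois Orbits of Torsion Values and Supersingular Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parameters $\lambda$ for which the point with abscissa $2$ on the Legendre curve has order $n$. We prove that their degree is at least a constant times $n^2$, which is the optimal order of growth, and that they are all conjugate over $\IQ$ when $n$ is large and odd. For all large $n$ we also prove that the $j$-invariants for which the zeros of the Weierstrass $\wp$-function have order $n$ form a single Galois orbit. The proofs use a congruence between Frobenius and multiplication by $p$ at a supersingular prime. It produces many points of bounded height in few $p$-adic sheets of a modular curve, and the arithmetic Hodge Index Theorem limits how far such points can concentrate.
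\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A section of infinite order of a non-isotrivial family of elliptic curves becomes a point of order $n$ at about $n^2$ parameters. These are its \emph{torsion values} of order $n$. For a family over a number field it is an open problem to determine their degrees. The irreducibility of the cyclotomic polynomials and Serre's Open Image Theorem suggest that the degrees grow like $n^2$, so that the number of Galois orbits is bounded independently of $n$.

We settle this problem for two classical sections. The first one is the section from which the work of Masser and Zannier~\cite{MZ10} on unlikely intersections started.

We need a little terminology. For $\lambda\ne 0,1$ let $E_\lambda$ be the Legendre curve $y^2=x(x-1)(x-\lambda)$ and let $P_\lambda=(2,\sqrt{2(2-\lambda)})$. The sign of the root plays no role. We write $T_n$ for the set of $\lambda$ such that $P_\lambda$ has order $n$. If $n$ is even, then $(n/2)P_\lambda$ is one of $(0,0),(1,0),(\lambda,0)$. This splits $T_n$ into three Galois stable subsets $T_n^0,T_n^1,T_n^\lambda$. For a prime $p$ not dividing $m$ we let $r_p(m)$ be the least $r\ge1$ with $p^r\equiv\pm1 \pmod m$.

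\begin{theorem}
\label{thm:legendre}
The following statements hold for all sufficiently large $n$.
\begin{enumerate}
\item[(i)] Every $\lambda\in T_n$ satisfies $[\IQ(\lambda):\IQ]\ge n^2/80$.
\item[(ii)] If $n$ is odd, then any two elements of $T_n$ are conjugate over $\IQ$.
\item[(iii)] If $n$ is even, then the same is true of $T_n^0$ and of $T_n^\lambda$. It is also true of $T_n^1$, except possibly if $n=4m$ with $m$ odd and $r_2(m)<4\log_2 m$. In that case $T_n^1$ consists of at most three Galois orbits.
\end{enumerate}
\end{theorem}

We are not able to remove the exception in (iii). It concerns only $X^{o(1)}$ integers $n\le X$, because $m$ must divide one of $O(\log X)$ integers $4^r-1\le X^8$. Part (i) has no such exception.

Our second section is given by the two zeros $\pm z_0$ of the Weierstrass $\wp$-function, for which Eichler and Zagier~\cite{EZ} found an integral formula. Here the answer is complete for large $n$. Let $\varphi_2(n)=n^2\prod_{\ell\mid n}(1-\ell^{-2})$ be the number of points of order $n$ on a complex elliptic curve.

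\begin{theorem}
\label{thm:wp}
Let $n$ be sufficiently large. The $j$-invariants of the complex tori on which the zeros of $\wp$ have order $n$ form a single Galois orbit over $\IQ$. It has $\varphi_2(n)/12$ elements.
\end{theorem}

We have not made the thresholds for $n$ explicit. If $n$ is coprime to $6$, then the proof of Theorem~\ref{thm:wp} uses a consequence of the Subspace Theorem.

Let us compare with earlier work. Torsion values have bounded height by a theorem of Silverman~\cite{Sil83}. The transcendence methods of Masser~\cite{Masser} and David~\cite{David} then bound their degree from below by a positive power of $n$, and such a bound is an essential ingredient of \cite{MZ10,MZ12}. The strongest published estimate that we know is of order $n/\log n$. It follows from the torsion bound of Gaudron and R\'emond~\cite{GR}. An argument that uses only the height of the fiber cannot do much better, as one sees from a fixed curve with complex multiplication.

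Masser and Zannier~\cite{MZ13} studied the two-variable ``bicyclotomic'' polynomials whose specializations define $T_n$. Stoll~\cite{Stoll} located torsion values in the Legendre family $2$-adically, and part (i) of Proposition~\ref{prop:ramlegendre} below is a calculation of the same kind. DeMarco, Wang, and Ye~\cite{DWY} and DeMarco and Mavraki~\cite{DM} proved that Galois orbits of torsion values equidistribute. Corvaja, Demeio, Masser, and Zannier~\cite{CDMZ} identified the archimedean limit measure. We use all three of these results.

We now describe the proof, say for odd $n$. All fibers in question have supersingular reduction above $2$. Reducing the section attaches to each torsion value a supersingular point of the modular curve $X_1(n)$, which we call its \emph{label}. A ramification calculation shows that each label accounts for the expected number of conjugates. What remains is to show that one Galois orbit $Z$ meets more than half of all labels.

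On labels, multiplication by $2$ agrees with the square of Frobenius. So if we multiply the section by all powers of $2$, we obtain $r_2(n)$ disjoint copies of $Z$ on the modular curve, and no new labels. If $Z$ misses many labels, then this union is unevenly distributed at $2$. The resulting contribution to an arithmetic self-intersection number is proportional to $r_2(n)$ per point. The only negative term of comparable size is $\log n$ per point, and it comes from the primes dividing $n$. As $2^{r_2(n)}\ge n-1$, the Hodge Index Theorem turns the comparison of two constants into a lower bound for the proportion of labels met. For the Legendre family we must pass to an isogenous curve to make the constants favorable.

The idea of playing Frobenius congruences against a height bound goes back to Dobrowolski~\cite{Dobrowolski}. Bost~\cite{Bost} applied the Hodge Index Theorem to Green functions supported on discs, and Favre and Rivera-Letelier~\cite{FRL} used small discs at all places to regularize energies. The action of Frobenius on supersingular points is classical.

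Section~\ref{sec:labels} contains the general inequality for the proportion of labels. In Section~\ref{sec:ramification} we compute ramification indices, and in Section~\ref{sec:height} we bound the height of the isogenous curve. Both theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples} lists some small cases. Appendix~\ref{app:adelic} records what we need from arithmetic intersection theory.

\subsection{Notation}

For each place $v$ of $\IQ$ we fix an embedding of $\IQbar$ into $\IC_v$, the completed algebraic closure of $\IQ_v$. For a prime $p$ we normalize $\ord_p(p)=1$ and $|p|_p=1/p$. We write $\IQ_p^{\mathrm{nr}}$ for the maximal unramified extension of $\IQ_p$. The absolute logarithmic Weil height is $h$, and $\log^+=\max\{0,\log\}$. If $X$ is a curve over $\IQ$, then $X_v$ denotes $X(\IC)$ for $v=\infty$ and the Berkovich analytification over $\IC_v$ otherwise. We normalize $dd^c$ so that $dd^c\log|t|_v$ is the Dirac mass at $0$ on the affine line. Finally, $O^*(B)$ stands for a complex number of modulus at most $B$.

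\section{Bounding the Proportion of Labels}
\label{sec:labels}

In this section $E$ is a family $y^2=x^3+a_2x^2+a_4x+a_6$ with $a_i\in\IZ[t]$, discriminant $\Delta\ne0$, and non-constant invariant $j$. For $m\ge5$ let $X=X_m$ be the smooth projective curve over $\IQ$ whose points above $\{\Delta\neq0\}$ are the pairs $(t,\pm Q)$ with $Q\in E_t$ of order $m$. The projection $\pi\colon X\to\IP^1$ has degree $N=\varphi_2(m)/2$ and is \'etale above $\{\Delta\ne0\}$.

Let $p\in\{2,3\}$ and $p\nmid m$. There is one supersingular curve $\widetilde E$ over $\ov\IF_p$, and it has $j=0$. We use the models $y^2+y=x^3$ over $\IF_2$ and $y^2=x^3-x$ over $\IF_3$. In both cases the square of the Frobenius endomorphism is $[-p]$. Set
\[
a=\tfrac12\#\mathrm{Aut}(\widetilde E),
\]
so $a=12$ if $p=2$ and $a=6$ if $p=3$. A non-trivial automorphism has at most $4$ fixed points. Hence $\mathrm{Aut}(\widetilde E)$ acts freely on the points of order $m$. Its $N/a$ orbits are called \emph{labels}. They are the supersingular points of $Y_1(m)$ over $\ov\IF_p$.

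The scheme $Y_1(m)$ is finite over the $j$-line over $\IZ[1/m]$, see \cite{KM}. So the natural morphism $X\to X_1(m)$, followed by reduction, assigns a label to each point of $X_p$ with $|j|_p<1$. The label is locally constant, since the preimage of a closed point under reduction is open.

We fix the following data.
\begin{itemize}
\item A normalized adelic divisor $\ov H$ on $\IP^1$, see Appendix~\ref{app:adelic}, and a real number $h_0\ge0$.
\item A function $f\in\IQ(t)$ of degree $d\ge1$ and a rational number $\gamma>0$.
\end{itemize}
Let $\Omega\subset\IP^1_p$ be the set where $|f|_p<1$. We assume that $|j|_p<1$ on $\Omega$ and that $\Omega$ has $g\le2$ connected components. If $g=2$, we assume that inertia preserves the two components and that Frobenius exchanges them.

A \emph{sheet} is the set of points of $X_p$ that lie above a given component of $\Omega$ and have a given label. There are $gN/a$ sheets. Each one is open and closed in $\pi^{-1}(\Omega)$ and is preserved by inertia. It has degree $a$ over its component of $\Omega$, because reduction is bijective on $m$-torsion points.

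We abbreviate
\[
r=r_p(m)\quad\text{and}\quad \vartheta=\min\Bigl\{1,\frac{\log m}{r\log p}\Bigr\}.
\]
This section is devoted to the following inequality.

\begin{proposition}
\label{prop:labels}
For every $\epsilon>0$ there is $C$, depending only on $\epsilon,p,E,$ and the data above, with the following property. Let $m\ge5$ be prime to $p$ and suppose that $X_m$ is geometrically connected. Let $t_0\in\IQbar$ satisfy $\Delta(t_0)\ne0$ and $h_{\ov H}(t_0)\le h_0$. Let $Q_0\in E_{t_0}$ have order $m$ and abscissa in $\IQ(t_0)$. Suppose that each place of $\IQ(t_0)$ above $p$ has ramification index at least $e$ and satisfies $\ord_p f(t_0)\ge\gamma$.

Let $\delta$ be the proportion of sheets that contain a Galois conjugate of $(t_0,\pm Q_0)$. If $er\ge C$, then
\begin{equation}
\label{eq:main}
\frac{\gamma}{d}(1-\delta)\le \frac{2h_0}{\log p}\,\delta+\frac{a\vartheta}{ge}+\epsilon.
\end{equation}
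\end{proposition}

A lower bound for $\delta$ gives a lower bound for degrees. Indeed, let $F\supset\IQ(t_0)$ be a number field whose ramification indices above $p$ are all at least $e'$. Each inertia orbit of embeddings $F\to\IC_p$ has at least $e'$ elements and sends $(t_0,\pm Q_0)$ into a single sheet. Therefore,
\begin{equation}
\label{eq:degree}
[F:\IQ]\ge e'\delta\,\frac{gN}{a}=e'\delta\,\frac{g\,\varphi_2(m)}{2a}.
\end{equation}

\begin{example}
\label{ex:bases}
We will use two families.
\begin{enumerate}
\item[(i)] The family $y^2=x^3-3t(t-1728)x-2t(t-1728)^2$ has $j=t$. Here $X_m=X_1(m)$ is geometrically connected. We refer to this case as the $j$-line.
\item[(ii)] The Legendre family with $\lambda=1-t^2$. Up to sign its monodromy group contains $\Gamma(4)$, which surjects onto $\mathrm{SL}_2(\IZ/m\IZ)$ for odd $m$. So $X_m$ is geometrically connected for odd $m$.
\end{enumerate}
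\end{example}

\subsection{Splitting Discs}

Fix an integer $A\ge1$ with $\deg a_i\le iA$ for all $i$. For a place $v$ and $t_0\in\IC_v$ we set
\[
\eta_v(t_0)=\frac{|\Delta(t_0)|_v}{\max\{1,|t_0|_v\}^{12A}}.
\]
This function is bounded, and it is at most $1$ if $v$ is finite. For a prime $\ell$ we set $\sigma_\ell=|m|_\ell\,\ell^{-1/(\ell-1)}$ if $\ell\mid m$ and $\sigma_\ell=1$ otherwise. We also set $\sigma_\infty=1$. We say that $\pi$ \emph{splits} over a disc if the preimage of the disc consists of $N$ disjoint copies of it.

\begin{lemma}
\label{lem:split}
Let $t_0\in\IC_v$ with $\Delta(t_0)\ne0$. If $v$ is finite, then $\pi$ splits over the open disc of radius $\sigma_v\eta_v(t_0)$ around $t_0$. If $v=\infty$, the same holds for the radius $c\,\eta_\infty(t_0)$, where $c>0$ depends only on $E$.
\end{lemma}
\begin{proof}
If $v=\infty$ and $c$ is small, then the disc contains no zero of $\Delta$. A covering of a complex disc is trivial.

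Let $v=\ell$ be finite and let $\cO$ be the valuation ring of $\IC_\ell$. We replace $a_i$ by $a_i/u^i$, where $|u|=\max\{1,|t_0|\}^A$. We then substitute $t=t_0+b\xi$, where $|b|=\eta_\ell(t_0)$. The new coefficients lie in $\cO+b\xi\cO[\xi]$, and the new discriminant has absolute value $|b|$ at $\xi=0$. So the discriminant is a constant times an element of $1+\xi\cO[\xi]$. It suffices to find an analytic section of $\pi$ on $|\xi|<\sigma_\ell$ through each point above $\xi=0$.

Suppose first that $|j(t_0)|\le1$. A change of variables gives the fiber at $\xi=0$ good reduction. Its parameters are integral and its scaling factor $u'$ satisfies $|u'|^{12}=|b|$, see Proposition VII.1.3~\cite{AEC}. We apply it to the whole family. As $|b/u'^6|\le1$, we obtain an elliptic curve over $\cO[[\xi]]$. By smoothness, a point $Q$ of order $m$ at $\xi=0$ extends to a point $Q'$ over $\cO[[\xi]]$. Then $mQ'$ lies in the formal group, with parameter $T\in\xi\cO[[\xi]]$. If $\ell\nmid m$, we can divide $T$ by $m$ in the formal group over $\cO[[\xi]]$. If $\ell\mid m$, we divide it by means of $\exp(m^{-1}\log T)$. This converges for $|\xi|<\sigma_\ell$ by the usual estimates for the formal logarithm and exponential, see Section IV.6~\cite{AEC}. Subtracting the result from $Q'$ gives an analytic $m$-torsion section through $Q$. It has order $m$ everywhere, because the $m$-torsion is \'etale over the disc.

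Suppose now that $|j(t_0)|>1$. Then $|c_4|>|b|^{1/3}\ge|b|$ at $\xi=0$. So $c_4$, and hence $j$, is a constant times an element of $1+\xi\cO[[\xi]]$. The same then holds for the Tate parameter $q=j^{-1}+744j^{-2}+\cdots$. By the binomial series, $q$ has an analytic $m$-th root on $|\xi|<\sigma_\ell$. Thus all $m$-torsion points of the Tate curve are analytic on this disc. This suffices, as the set of points of order $m$ up to sign is insensitive to quadratic twists.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:labels}}

Let $Z\subset X(\IQbar)$ be the Galois orbit of $(t_0,\pm Q_0)$ and let $U\subset X_p$ be the union of the sheets that meet $Z$. The set $U$ is stable under the Galois group of $\IQ_p$. So it has degree $\delta N$ over each component of $\Omega$. We define
\[
W=\{(t,\pm p^iQ):(t,\pm Q)\in Z,\ 0\le i<r\}.
\]
The square of a Frobenius element preserves each component of $\Omega$ and acts on labels as multiplication by $p$. Hence
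\[
W\subset U.
\]
The map $\pi$ is injective on $Z$, as the abscissa of $Q_0$ lies in $\IQ(t_0)$. So (\ref{eq:degree}) gives
\begin{equation}
\label{eq:sizeW}
w:=\#W=r\,[\IQ(t_0):\IQ]\ge re\delta\,\frac{gN}{a}.
\end{equation}

Let $\epsilon'>0$. Below, $c_1$ and $c_2$ depend only on $\epsilon'$ and the fixed data. We construct three adelic divisors on $X$. The first one is $\ov L=\pi^*\ov H$. It has degree $N$ and $\ov L{}^2=0$. We write $\nu_v$ for the curvature measures of $\ov H$.

\medskip
\noindent\textbf{The vertical divisor.}
Set $G=\gamma\log p$ and $\chi=\min\{G,\log^+|1/f|_p\}$. This is a model function on $\IP^1_p$ and $\Omega=\{\chi>0\}$. The measure $dd^c\chi$ is the pullback under $f$ of the Dirac mass at the point of the disc $|f|\le1$ minus the Dirac mass at the point of the disc $|f|\le p^{-\gamma}$. Therefore, $\int\chi\,dd^c\chi=-dG$.

We define
\[
\phi=(\mathbf 1_U-\delta)\cdot(\chi\circ\pi)
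\]
on $X_p$. The first factor is locally constant where the second is non-zero. So $\phi$, like $\chi\circ\pi$, factors through a retraction to a finite graph and is piecewise affine there. Thus it is a Galois invariant model function. Let $\ov\Phi$ be the zero divisor with Green function $\phi$ at $p$ and $0$ elsewhere.

On each fiber above $\Omega$, counted with multiplicities, the function $\mathbf 1_U-\delta$ has sum $0$ and its square has sum $N\delta(1-\delta)$. Moreover, $dd^c\phi=(\mathbf 1_U-\delta)\pi^*dd^c\chi$ on $\pi^{-1}(\Omega)$. By (\ref{eq:intersection}) we find
\begin{equation}
\label{eq:Phi}
\ov\Phi\cdot\ov L=0\quad\text{and}\quad \ov\Phi{}^2=\int\phi\,dd^c\phi=-N\delta(1-\delta)dG.
\end{equation}

\medskip
\noindent\textbf{The horizontal divisor.}
Let $S$ be a finite set of places, containing $p$ and $\infty$, outside of which $\nu_v$ is the Dirac mass at the Gauss point. For $x\in W$ we set
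\[
\rho_{x,v}=b_v\,\sigma_v\,\eta_v(t(x)).
\]
Here $b_v=1$ for $v\notin S$. For $v\in S$ we take $b_v\in|\IQ^\times|_v$ so small that the following hold.
\begin{enumerate}
\item[(a)] The map $\pi$ splits over the open disc of radius $\rho_{x,v}$ around $t(x)$.
\item[(b)] We have $\sum_{v\in S}\int\log^+(\rho_{x,v}/|t-t(x)|_v)\,d\nu_v\le\epsilon'$.
\item[(c)] The function $\chi$ is constant on the closed disc of radius $\rho_{x,p}$ around $t(x)$.
\end{enumerate}
Lemmas~\ref{lem:split} and \ref{lem:smalldiscs} give (a) and (b). Condition (c) can be met since $\chi$ is a model function. The $b_v$ are independent of $m$ and $W$. For $v\notin S$, condition (a) holds too, and the integral in (b) vanishes because $\rho_{x,v}\le1$.

Let $B_{x,v}\subset X_v$ be the copy of the disc in (a) that contains $x$. Let $g_{x,v}$ be $\log(\rho_{x,v}/|t-t(x)|_v)$ on $B_{x,v}$ and $0$ elsewhere. This is a non-negative Green function for $x$. Its curvature is a probability measure on the boundary of $B_{x,v}$. For all but finitely many $v$ we have $\rho_{x,v}=1$, and $B_{x,v}$ is the residue class of $x$ in a smooth model of $X$. So the divisor $\sum_{x\in W}[x]$ and the functions $g_v=\sum_{x\in W}g_{x,v}$ form an adelic divisor $\ov M$ of degree $w$.

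We compute $\ov M{}^2$ by (\ref{eq:intersection}). The integrals that appear are non-negative. For the height of $x\in W$ we use the local parameter $t-t(x)$. Since all $g_{x',v}$ are non-negative,
\[
\ov M{}^2\ge\sum_v\sum_{x\in W}\lim_{y\to x}\bigl(g_v(y)+\log|t(y)-t(x)|_v\bigr)\ge\sum_v\sum_{x\in W}\log\rho_{x,v}.
\]
The product formula gives $\sum_v\sum_{x\in W}\log\eta_v(t(x))=-12Aw\,h(t_0)$, and $h(t_0)$ is bounded in terms of $h_0$ and $\ov H$. Furthermore,
\[
-\sum_v\log\sigma_v=\log m+\sum_{\ell\mid m}\frac{\log\ell}{\ell-1}\le(1+\epsilon')\log m+c_1.
\]
It follows that
\begin{equation}
\label{eq:MM}
\ov M{}^2\ge-w\bigl((1+\epsilon')\log m+c_2\bigr).
\end{equation}

By (c), the function $\chi\circ\pi$ equals $G$ on the closure of $B_{x,p}$. This closure is connected and contains $x\in U$, so it lies in $U$. Together with (b) and (\ref{eq:intersection}) we obtain
\begin{equation}
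\label{eq:ML}
\ov M\cdot\ov\Phi=w(1-\delta)G\quad\text{and}\quad \ov M\cdot\ov L\le w(h_0+\epsilon').
\end{equation}

\medskip
\noindent\textbf{Conclusion.}
The adelic divisor
\[
\ov M-\frac wN\,\ov L+\frac{w}{N\delta d}\,\ov\Phi
\]
has degree $0$, and $X$ is geometrically connected. By Theorem~\ref{thm:hodge} its self-intersection is at most $0$. We expand using (\ref{eq:Phi}), (\ref{eq:MM}), and (\ref{eq:ML}) and find
\[
0\ge-w\bigl((1+\epsilon')\log m+c_2\bigr)-\frac{2w^2}{N}(h_0+\epsilon')+\frac{w^2(1-\delta)G}{N\delta d}.
\]
We multiply by $N\delta/w^2$ and apply (\ref{eq:sizeW}). This yields
\[
\frac Gd(1-\delta)\le2(h_0+\epsilon')\delta+\frac{a}{ge}\cdot\frac{(1+\epsilon')\log m+c_2}{r}.
\]
As $m\le p^r+1$, we have $\log m\le\vartheta r\log p+\log2$. Inequality (\ref{eq:main}) follows on dividing by $\log p$ and choosing first $\epsilon'$ small and then $C$ large.\qed

\section{Ramification of Torsion Values}
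\label{sec:ramification}

We now determine where our torsion values lie $p$-adically and how much they ramify. Let $R\neq0$ be a point in the kernel of reduction of an elliptic curve with good reduction. We set $\tau(R)=\ord_p(X(R)/Y(R))$, where $X,Y$ are the coordinates of any Weierstrass model with good reduction. Then $\ord_pX(R)=-2\tau(R)$. The number $\tau(R)$ lies in the value group of every field over which $R$ is rational and the curve has good reduction.

\subsection{The Legendre Family}

In this subsection $\ord=\ord_2$. We write $n=2^km$ with $m$ odd. We call $\lambda\in T_n$ \emph{special} if $k\ge2$ and $\lambda\in T_n^1$. We set
\begin{equation}
\label{def:e0}
e_0=\begin{cases}6\cdot4^{\max\{k-1,0\}}&\text{if $\lambda$ is not special},\\ 3\cdot4^{k-1}&\text{if $\lambda$ is special}.\end{cases}
\end{equation}
The next proposition applies to all conjugates of $\lambda$, and hence to all places above $2$.

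\begin{proposition}
\label{prop:ramlegendre}
Let $n\nmid4$, let $\lambda\in T_n$, and put $z=\lambda/4$.
\begin{enumerate}
\item[(i)] We have $\ord(z-1)>0$. If $m>1$, then both $z^2+2z-1$ and $z^2-4z+1$ have valuation at least $4/3$.
\item[(ii)] If $\lambda$ is special, then $1-\lambda$ and $2(2-\lambda)$ are squares in $\IQ(\lambda)$.
\item[(iii)] If $m\ge5$, then $e_0$ divides the ramification index of $\IQ_2(\lambda)/\IQ_2$.
\item[(iv)] If $m\le3$ and $k\ge3$, then $[\IQ_2(\lambda):\IQ_2]\ge\varphi_2(n)/12$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (i) and (ii)]
We write $P=P_\lambda$. Duplication acts on abscissas by
\[
x\mapsto\frac{(x^2-\lambda)^2}{4x(x-1)(x-\lambda)}.
\]
Let $o=\ord\lambda$. If $\ord x<\min\{0,o\}$, then this map lowers the valuation by $2$. So every non-zero torsion point satisfies $\ord x\ge\min\{0,o\}$.

We have $x(2P)=(4-\lambda)^2/(8(2-\lambda))$. If $o<2$, then
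\[
\ord x(2P)\le2o-3-\min\{1,o\}<\min\{0,o\},
\]
which is impossible. So $o\ge2$. If $\ord(\lambda-4)=2$, then $x(2P)$ is a unit and $\ord x(4P)<0$, which is again impossible. Therefore, $\ord(z-1)>0$. In particular, the discriminant $\Delta=16\lambda^2(1-\lambda)^2$ has valuation $8$ and $\ord j=4$. So $E_\lambda$ has potentially good supersingular reduction.

Suppose $m>1$. Then $P$ has integral coordinates on a model with good reduction. If $\Psi_3$ is the third division polynomial, then $\Psi_3(P)^3/\Delta^2$ does not depend on the model, so it is integral. On the Legendre model $\Psi_3(P)=-16(z^2+2z-1)$. Hence $(z+1)^2-2=z^2+2z-1$ has valuation at least $4/3$. This forces $\ord(z+1)=1/2$. Part (i) now follows from
\[
z^2-4z+1=(z^2+2z-1)-6(z+1)+8.
\]

If $\lambda$ is special, then $R=(n/4)P$ satisfies $2R=(1,0)$. So $R=(1+s,\pm s(1+s))$ with $s^2=1-\lambda$. The abscissa of a multiple of $P$ lies in $\IQ(\lambda)$. Hence $s\in\IQ(\lambda)$ and $R$ is rational over $\IQ(\lambda)$. As $R\ne-R$, no automorphism fixing $\lambda$ sends $P$ to $-P$. This proves (ii).
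\end{proof}

The remaining parts require the valuations of the points of $2$-power order.

\begin{lemma}
\label{lem:tau}
Suppose $\ord\lambda=2$ and let $R\in E_\lambda$ have order $2^i$ with $i\ge1$. Then $\tau(R)=4/(6\cdot4^{i-1})$ if $2^{i-1}R=(1,0)$, and $\tau(R)=1/(6\cdot4^{i-1})$ otherwise.
\end{lemma}
\begin{proof}
The coordinate $X$ of a good model is related to $x$ by $x=u^2X+x_0$, where $\ord u^2=(\ord\Delta)/6=4/3$. Let $X_0,X_1,X_\lambda$ be its values at the points of order $2$. They have negative valuations, as the reduction is supersingular. For the same reason $b_6$ is a unit, so $X_0X_1X_\lambda=-b_6/4$ has valuation $-2$. Now $\ord(X_0-X_\lambda)=2/3$ shows that $\ord X_0=\ord X_\lambda>-1$. Then $\ord(X_1-X_0)=-4/3$ gives $\ord X_1=-4/3$, and hence $\ord X_0=-1/3$. This is the case $i=1$.

By Weierstrass preparation, the series $[2](T)$ is a unit times $T(T-T_0)(T-T_\lambda)(T-T_1)$. The non-zero roots have valuations $1/6,1/6,2/3$. So $\tau(2R)=4\tau(R)$ if $\tau(R)<1/6$. Moreover, $\tau(2R)\ge2/3$ if $\tau(R)=1/6$, and $\tau(2R)>2/3$ if $\tau(R)>1/6$. It follows that $\tau(R)=\tau(2R)/4$ whenever $\tau(2R)\le2/3$. We conclude by induction on $i$.
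\end{proof}

\begin{proof}[Proof of (iii) and (iv)]
Let $K=\IQ_2^{\mathrm{nr}}(\lambda)$ and $e=[K:\IQ_2^{\mathrm{nr}}]$. Let $E^*$ be the quadratic twist of $E_\lambda$ over $K$ on which $P$ is rational. If $\lambda$ is special, then $E^*=E_\lambda$ by (ii). In this case $2$, $2-1$, and $2-\lambda$ are squares in $K(\sqrt2)$. So $P=2P'$ for a point $P'$ that is rational over $K(\sqrt2)$.

By Serre and Tate~\cite{ST}, inertia acts on the odd torsion of $E^*$ through a subgroup of $\mathrm{Aut}(\widetilde E)$. The curve acquires good reduction over an extension whose degree is the order of this subgroup. The subgroup fixes a point of order $m$. So it is trivial if $m\ge5$, and its order divides $3$ if $m=3$.

Let $m\ge5$. If $k\le1$, we apply Lemma~\ref{lem:tau} to $(0,0)$ and get $6\mid e$. If $k\ge2$ and $\lambda$ is not special, we apply it to the $2$-primary part of $P$ and get $6\cdot4^{k-1}\mid e$. If $\lambda$ is special, we apply it to the $2$-primary part of $P'$, which has order $2^{k+1}$, and get $6\cdot4^{k-1}\mid2e$. This proves (iii).

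For $m=3$ the same argument gives $e_0\mid3e$. As $\varphi_2(n)/12=2\cdot4^{k-1}$, we find
\begin{equation}
\label{eq:smallm}
e\ge\varphi_2(n)/12\ \text{ if $\lambda$ is not special},\qquad e\ge\varphi_2(n)/24\ \text{ if $\lambda$ is special}.
\end{equation}
For $m=1$ we take $R=P$ if $\lambda$ is not special and $R=P'$ if it is. In both cases $\tau(2R)=1/(6\cdot4^{k-2})>\tau(R)$. So
\[
\ord\bigl(x(2R)-x(R)\bigr)=\frac43-2\tau(2R)=\frac{4^{k-1}-1}{3\cdot4^{k-2}}.
\]
The denominator of this fraction in lowest terms is $4^{k-2}=\varphi_2(n)/12$. Thus (\ref{eq:smallm}) holds again.

Finally, let $\lambda$ be special and $s^2=1-\lambda$. Then $(1+s)/2\in\IQ_2(\lambda)$ is a root of $Y^2-Y+z$, which reduces to $Y^2+Y+1$. So the residue degree of $\IQ_2(\lambda)$ is even. Part (iv) follows.
\end{proof}

\subsection{The Zeros of $\wp$}

Let $S_n$ be the set of $j$-invariants in Theorem~\ref{thm:wp}. The zeros of $\wp$ are the points with $x=0$ on a short Weierstrass model. They have order $3$ if $j=0$ and order $2$ if $j=1728$. Let $n\ge4$. After rescaling and completing the square, we see that $j\in S_n$ if and only if $P=(0,0)$ has order $n$ on
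\begin{equation}
\label{eq:wpmodel}
y^2+y=x^3+tx,\quad\text{where}\quad j=1728\,\frac{64s}{64s+27}\quad\text{and}\quad s=t^3.
\end{equation}
Note that $\IQ(j)=\IQ(s)$.

\begin{proposition}
\label{prop:ramwp}
Let $p\in\{2,3\}$ and $n=p^km$ with $p\nmid m$ and $m\ge5$. Let $j\in S_n$ and let $e$ be the ramification index of $\IQ_p(j)/\IQ_p$.
\begin{enumerate}
\item[(i)] If $p=2$, then $\ord_2j=12$ and $2\varphi_2(2^k)$ divides $e$.
\item[(ii)] If $p=3$, then $\ord_3(j-1728)=6$ and $\varphi_2(3^k)$ divides $e$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that $t$ is a $p$-adic unit. We have $x(2P)=t^2$. If $|t|_p>1$, then dividing $x$ by $t^{1/2}$ gives an integral model on which $2P$ lies in the kernel of reduction. So the order of $2P$ is a power of $p$, which contradicts $m\ge5$. If $|t|_p<1$, then $P$ reduces to a smooth point of $y^2+y=x^3$ of order $3$. So the order of $3P$ is a power of $p$, again a contradiction. The valuations of $j$ and of $j-1728=-1728\cdot27/(64s+27)$ follow.

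Let $K=\IQ_p^{\mathrm{nr}}(s)$. If $p=2$, then $t\in K$ and we use the model (\ref{eq:wpmodel}). If $p=3$, we use the model $y^2=x^3+4sx+2s$, on which $P=(0,\sqrt{2s})$. In both cases the model has good reduction and $P$ is rational over $K$. The Hasse invariant vanishes modulo $p$. So $[p](T)$ is congruent modulo $p$ to a series that starts with a unit times $T^{p^2}$. Its Newton polygon shows that a point of order $p^k>1$ has $\tau=1/\varphi_2(p^k)$. Applying this to the $p$-primary part of $P$ proves (ii).

Let $p=2$ and write $P=P_1+P_2$, with $P_1$ of order $m$ and $P_2$ of order $2^k$. If $k=0$, then $x(P_1)=0$. If $k\ge1$, then $\ord_2x(P_1)=\tau(P_2)=1/\varphi_2(2^k)<1$, because the invariant differential is $dx/(2y+1)$ and $2y+1$ is a unit at $P$. As $m$ is odd, $P_1=2Q$ for a multiple $Q$ of $P_1$. Its abscissa $\xi\in K$ is integral, and the duplication formula reads
\[
(\xi^2-t)^2=2\xi+x(P_1)(4\xi^3+4t\xi+1).
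\]
The right-hand side has positive valuation, so $\xi$ is a unit. In both cases we conclude that $\ord_2(\xi^2-t)=1/(2\varphi_2(2^k))$. This proves (i).
\end{proof}

\section{The Height of an Isogenous Curve}
\label{sec:height}

The quotient of $E_\lambda$ by the point $(1,0)$ is
\[
E'_\lambda\colon\ Y^2=X\bigl(X^2-2(2-\lambda)X+\lambda^2\bigr).
\]
The image $Q_\lambda$ of $P_\lambda$ has abscissa $2(2-\lambda)$. The $j$-invariant of $E'_\lambda$ is $2^{12}J(\lambda)$, where
\begin{equation}
\label{def:J}
J(\lambda)=\frac{(\lambda^2-16\lambda+16)^3}{256\lambda^4(1-\lambda)}=\frac{(z^2-4z+1)^3}{16z^4(1-4z)}\quad\text{with}\quad z=\frac\lambda4.
\end{equation}
At our torsion values this curve lies much deeper in the supersingular disc than $E_\lambda$ does. The price is that $J(\lambda)$ has positive height, and we need a numerical bound for it.

\begin{proposition}
\label{prop:height}
Let $n$ be sufficiently large and not a power of $2$. Let $\lambda\in T_n$ and $J=J(\lambda)$.
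\begin{enumerate}
\item[(i)] We have $\ord_2J\ge0$ and $2^{12}J\ne0,1728$.
\item[(ii)] An automorphism of $\IQbar$ that fixes $J$ fixes the isomorphism class of $(E'_\lambda,\pm Q_\lambda)$. Moreover, $[\IQ(\lambda):\IQ(J)]\le2$.
\item[(iii)] We have $h(J)\le1.3$.
\end{enumerate}
\end{proposition}

Consider any curve $Y^2=(X-\alpha_1)(X-\alpha_2)(X-\alpha_3)$. Let $\pm Q_i$ be the points with abscissa $\alpha_1+\alpha_2+\alpha_3-2\alpha_i$. This definition is invariant under affine changes of $X$. The point $Q_\lambda$ is the one attached to the root $\alpha_1=0$, which generates the kernel of the dual isogeny.

\begin{proof}[Proof of (i) and (ii)]
Part (i) follows from (\ref{def:J}) and Proposition~\ref{prop:ramlegendre}(i), after discarding finitely many $\lambda$.

If $(\alpha_1,\alpha_2,\alpha_3)=(0,1,\mu)$, then $Q_1$ and $Q_2$ have ordinates $\sqrt{\mu(\mu+1)}$ and $\sqrt{(1-\mu)(\mu-2)}$. These generate distinct quadratic extensions of $\IC(\mu)$. Each extension is ramified at a place of good reduction, so neither section is torsion. There is an automorphism that negates one section and fixes the other, so they are linearly independent. Masser and Zannier~\cite{MZ12} proved that two independent sections are simultaneously torsion for only finitely many $\mu$. So for large $n$, the point $Q_\lambda=Q_1$ is the only torsion point among $Q_1,Q_2,Q_3$ on $E'_\lambda$.

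An automorphism that fixes $J$ therefore preserves the isomorphism class of the triple $(E'_\lambda,(0,0),\pm Q_\lambda)$. It then also preserves that of $(E_\lambda,(1,0))$, and so it sends $\lambda$ to $\lambda$ or to $\lambda/(\lambda-1)$.
\end{proof}

For part (iii) we need an archimedean estimate.

\begin{lemma}
\label{lem:tate}
Let $E'$ be a complex elliptic curve with $|j(E')|\ge2^{12}$. Write $E'=\IC^\times/q^\IZ$ with $|q|$ minimal, and represent $\pm Q_i$ by $u_i$ with $|q|^{1/2}\le|u_i|\le1$. Then $|q|\le1/3200$, all $|u_i|$ exceed $1/9$, and
\[
\sum_{i=1}^3(\log|u_i|)^2\le5.06.
\]
\end{lemma}
\begin{proof}
Write $|q|=e^{-2\pi y}$ with $y\ge\sqrt3/2$. The Fourier coefficients of $j$ are positive, so $|j(E')|\le j(iy)$. The function $j(iy)=j(i/y)$ increases for $y\ge1$. If $e^{-2\pi y}=1/3200$, then $y>2/\sqrt3$ and $j(iy)<4010$. This gives the bound for $|q|$. In particular, $|q|^{1/2}\le0.01768$.

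Let $\kappa(u)=u/(1-u)^2$, so $|\kappa(u)|\le\kappa(|u|)$ for $|u|<1$. An abscissa on $E'$ is
\[
X(u)=\kappa(u)+\sum_{l\ge1}\bigl(\kappa(q^lu)+\kappa(q^l/u)-2\kappa(q^l)\bigr).
\]
Bounding the terms one by one gives
\begin{equation}
\label{eq:Xkappa}
|X(u)-\kappa(u)|\le(1.04/|u|+3.03)|q|\quad\text{for}\quad|q|^{1/2}\le|u|\le1.
\end{equation}
At the points of order $2$ it gives
\[
X(-1)=-\tfrac14+O^*(4.1|q|)\quad\text{and}\quad X(\pm q^{1/2})=\pm2q^{1/2}+O^*(6.2|q|).
\]
So after renumbering the $Q_i$, we have
\[
X(u_1)=\tfrac14+O^*(17|q|)\quad\text{and}\quad X(u_{2}),X(u_3)=-\tfrac14\pm4q^{1/2}+O^*(17|q|).
\]
Thus $|X(u_i)|\ge0.173$, and (\ref{eq:Xkappa}) gives $|\kappa(u_i)|\ge0.153>\kappa(1/9)$. Hence $|u_i|>1/9$. Now (\ref{eq:Xkappa}) improves to $|X(u_i)-\kappa(u_i)|\le13|q|$. Note that $30|q|<0.0094$.

For $i=1$ we get $|\kappa(u_1)|>0.24=\kappa(1/6)$. So $(\log|u_1|)^2\le(\log6)^2<3.211$.

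For $i=2,3$ set $w_i=(1+u_i)/(1-u_i)$ and $\xi_i=\mathrm{Re}\,w_i\ge0$. Then
\[
w_i^2=1+4\kappa(u_i)=\pm16q^{1/2}+O^*(0.0376),
\]
with opposite signs for the two indices. So $|w_i|^2\le0.3205$ and $\xi_i\le0.567$. Moreover,
\[
\xi_2^2+\xi_3^2=\tfrac12\bigl(|w_2|^2+|w_3|^2+\mathrm{Re}(w_2^2+w_3^2)\bigr)\le0.3581.
\]
By convexity on $[0,0.567]$,
\[
\log\frac1{|u_i|}=\log\left|\frac{1+w_i}{1-w_i}\right|\le\log\frac{1+\xi_i}{1-\xi_i}\le2.27\,\xi_i.
\]
The sum in the lemma is thus at most $3.211+2.27^2\cdot0.3581<5.06$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $(\lambda_l)$ be a sequence of distinct torsion values whose orders are not powers of $2$. It suffices to show that $h(J(\lambda_l))$ tends to a limit less than $1.3$. Let $\ov H_P$ and its measures $\nu_v$ be as in Lemma~\ref{lem:dwy}. The poles of $J$ are $0,1,\infty$, and they have height $0$ for $\ov H_P$. So Lemma~\ref{lem:limit} gives
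\[
\lim_{l\to\infty}h(J(\lambda_l))=\sum_v\int\log^+|J|_v\,d\nu_v.
\]
At an odd prime the integral vanishes, as $J$ has Gauss norm $1$. It vanishes at $2$ as well, since $\nu_2$ is supported on $\{|J|_2\le1\}$ by (i) and equidistribution.

It remains to treat $v=\infty$. For a family $\IC^\times/q^\IZ$ with a section $u$, the Betti form is $dd^c$ of $(\log|u|)^2/(2\log|1/q|)$. An isogeny of degree $2$ doubles the Betti form. So by Lemma~\ref{lem:dwy}, a local potential of $\nu_\infty$ is $(\log|u|)^2/\log|1/q|$, where $q$ and $u$ are local holomorphic branches that describe $E'_\lambda$ and $Q_\lambda$. On $\{|J|\ge1\}$ we may use the representatives from Lemma~\ref{lem:tate}. Indeed, they stay away from $|u|=|q|^{1/2}$, and $(\log|u|)^2$ is invariant under $u\mapsto1/u$.

A value $\zeta$ of $J$ with $|\zeta|\ge1$ has six preimages, two for each of $Q_1,Q_2,Q_3$. So the direct image of $\nu_\infty$ under $J$ equals $dd^c\Theta$ on $\{|\zeta|>1\}$, where
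\[
\Theta(\zeta)=\frac{2}{\log|1/q|}\sum_{i=1}^3(\log|u_i|)^2.
\]
The finitely many branch points of the $u_i$ do not matter, because $\Theta$ is continuous and $\nu_\infty$ has no atoms. By Lemma~\ref{lem:tate}, $\Theta$ tends to $0$ at infinity. Jensen's Formula in the coordinate $1/\zeta$ now gives
\[
\int\log^+|J|\,d\nu_\infty=\frac1{2\pi}\int_0^{2\pi}\Theta(e^{i\theta})\,d\theta\le\frac{2\cdot5.06}{\log3200}<1.26.\qedhere
\]
\end{proof}

\section{Proof of Main Results}
\label{sec:proofs}

In both theorems we compare a lower bound for the size of a Galois orbit with an upper bound for the number of torsion values. We start with the upper bound in the Legendre case. A \emph{class} is the set $T_n$ for odd $n$, or one of $T_n^0,T_n^1,T_n^\lambda$ for even $n$. We set $D(n)=\varphi_2(n)/4$ for odd $n$ and $D(n)=\varphi_2(n)/12$ for even $n$.

\begin{lemma}
\label{lem:count}
Each class has at most $(1+o(1))D(n)$ elements as $n\to\infty$.
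\end{lemma}
\begin{proof}
Let $\mathcal R$ be the set of points $R$ of order $n$ on the generic Legendre curve, with $(n/2)R$ prescribed if $n$ is even. Then $\#\mathcal R=4D(n)$. The $x(R)$ are integral over $\IQ[\lambda]$, and the generic point with abscissa $2$ has infinite order. So
\[
B=\prod_{R\in\mathcal R/\pm1}(2-x(R))
\]
is a non-zero polynomial in $\lambda$. It vanishes on the class.

We bound its degree using the valuation at $\lambda=\infty$. The substitution $x\mapsto x/\lambda$ turns $E_\lambda$ into $E_{1/\lambda}$. This is a Tate curve with $\ord_\infty q=2$ whose reduction has its node at the origin. Let $R$ correspond to a root of unity times $q^{\beta(R)}$, where $|\beta(R)|\le1/2$. The series $X(u)$ from the proof of Lemma~\ref{lem:tate} shows that $\ord_\infty(x(R)/\lambda)\ge2|\beta(R)|$. Hence
\[
\deg B\le\frac12\sum_{R\in\mathcal R}(1-2|\beta(R)|).
\]
The set $\mathcal R$ consists of the primitive vectors of $(\IZ/n\IZ)^2$, with a prescribed residue modulo $2$ if $n$ is even. By inclusion--exclusion, the number of $R$ with $\beta(R)$ in an interval $I$ is $|I|\cdot\#\mathcal R+O(n^{1+o(1)})$. So $\deg B\le(1/4+o(1))\#\mathcal R$.
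\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:legendre}]
Let $n=2^km$ be large, with $m$ odd, and let $\lambda\in T_n$. If $m\le3$, then $[\IQ(\lambda):\IQ]\ge D(n)$ by Proposition~\ref{prop:ramlegendre}(iv). So we assume $m\ge5$. Let $e_0$ be as in (\ref{def:e0}). Observe that $e_0\,r_2(m)\to\infty$ as $n\to\infty$.

\medskip
\noindent\textbf{Step 1.} We apply Proposition~\ref{prop:labels} on the $j$-line with $p=2$. We take $f=j$ and $\gamma=12$, so $d=g=1$. For $\ov H$ we take the normalized divisor with height $h(j/2^{12})$, and $h_0=1.3$. The point is $t_0=2^{12}J(\lambda)$, and $Q_0$ corresponds to $2^kQ_\lambda$. By Propositions~\ref{prop:ramlegendre}(iii) and \ref{prop:height}, the hypotheses hold with $e=e_0/2\ge3$. We obtain
\[
12(1-\delta)\le\frac{2.6}{\log2}\,\delta+4+\epsilon.
\]
As $2.6/\log2<3.76$, a small choice of $\epsilon$ gives $\delta\ge0.505$. Now (\ref{eq:degree}) with $F=\IQ(\lambda)$ and $e'=e_0$ yields
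\begin{equation}
\label{eq:step1}
[\IQ(\lambda):\IQ]\ge0.505\,\frac{e_0\varphi_2(m)}{24}=\begin{cases}0.505\,D(n)&\text{if $\lambda$ is not special},\\ 0.2525\,D(n)&\text{if $\lambda$ is special}.\end{cases}
\end{equation}
Part (i) follows because $\varphi_2(n)\ge6n^2/\pi^2$. By Lemma~\ref{lem:count}, a class of non-special parameters contains at most one Galois orbit. A class of special parameters contains at most three.

\medskip
\noindent\textbf{Step 2.} Let $\lambda$ be special. We apply Proposition~\ref{prop:labels} to the family in Example~\ref{ex:bases}(ii), again with $p=2$. We take $f=z^2+2z-1$ with $z=(1-t^2)/4$, so $d=4$, and $\gamma=4/3$.

The set $\Omega$ is given by $|z-1|_2<1$, and $\ord_2j=4$ on it. The coordinate $Y=(1+t)/2$ satisfies $Y^2-Y+z=0$. So $\Omega$ consists of the two residue discs on which $Y$ reduces to a primitive cube root of unity. Thus $g=2$, and the Galois group acts on the components as required.

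For $\ov H$ we take one half of the pullback of $\ov H_P$ from Lemma~\ref{lem:dwy}, and $h_0=0$. The point is $t_0=\sqrt{1-\lambda}$ with $Q_0=2^kP_\lambda$. By Proposition~\ref{prop:ramlegendre} we have $\IQ(t_0)=\IQ(\lambda)$, and the hypotheses hold with $e=3\cdot4^{k-1}$. We obtain
\begin{equation}
\label{eq:step2}
1-\delta\le\frac{6\vartheta}{4^{k-1}}+3\epsilon.
\end{equation}
Suppose $k\ge3$ or $r_2(m)\ge4\log_2m$. Then the first term on the right is at most $3/8$, and so $\delta\ge0.6$ for small $\epsilon$. By (\ref{eq:degree}),
\[
[\IQ(\lambda):\IQ]\ge0.6\cdot3\cdot4^{k-1}\,\frac{\varphi_2(m)}{12}=0.6\,D(n).
\]
Lemma~\ref{lem:count} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Let $n\ge4$. Consider the product of $\wp(R)/(2\pi i)^2$ over the points $R$ of order $n$ up to sign. It is a modular form of level $1$ and weight $\varphi_2(n)$ with rational Fourier coefficients, and its weight is divisible by $12$. At the cusp each factor tends to $1/12$ or to $1/12+\zeta/(1-\zeta)^2$ for a root of unity $\zeta\ne1$. These limits are non-zero, since $\zeta/(1-\zeta)^2\le-1/4$. Dividing by a power of the discriminant form gives a polynomial in $\IQ[j]$ of degree $\varphi_2(n)/12$ whose set of roots is $S_n$. It is irreducible as soon as every $j\in S_n$ has degree greater than $\varphi_2(n)/24$. We now verify this for large $n$.

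Let $p\in\{2,3\}$ and $n=p^km$ with $p\nmid m$ and $m\ge5$. We apply Proposition~\ref{prop:labels} on the $j$-line to $p^k$ times a zero of $\wp$. We use the divisor $\ov H_\wp$ from Lemma~\ref{lem:dm} and $h_0=0$. By Proposition~\ref{prop:ramwp} we may take
\[
(f,\gamma,e)=\begin{cases}(j,\ 12,\ 2\varphi_2(2^k))&\text{if }p=2,\\ (j-1728,\ 6,\ \varphi_2(3^k))&\text{if }p=3.\end{cases}
\]
In both cases $\gamma=a$ and $d=g=1$, and $er\to\infty$ with $n$. So (\ref{eq:main}) and (\ref{eq:degree}) give
\[
[\IQ(j):\IQ]\ge\Bigl(1-\frac\vartheta e-o(1)\Bigr)\frac{\varphi_2(n)}{12}.
\]
It remains to choose $p$ such that $m\ge5$ and $\vartheta/e\le1/3$.

If $n$ is even and its odd part is at least $5$, we take $p=2$, and then $e\ge6$. If $3\mid n$ and the part of $n$ prime to $3$ is at least $5$, we take $p=3$, and then $e\ge8$. Any other large $n$ is a power of $2$, a power of $3$, or coprime to $6$.

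If $n$ is a power of $2$, then $r_3(n)=n/4$. If $n$ is a power of $3$, then $r_2(n)=n/3$. In both cases $\vartheta\to0$. Finally, let $n$ be coprime to $6$. Then $n$ divides both $u-1$ and $u'-1$, where $u=4^{r_2(n)}$ and $u'=9^{r_3(n)}$. Corvaja and Zannier~\cite{CZ} proved that, for each $\epsilon>0$,
\[
\gcd(u-1,u'-1)\le\max\{u,u'\}^\epsilon
\]
for all but finitely many pairs of multiplicatively independent positive integers composed of primes from a fixed finite set. Hence $\max\{r_2(n),r_3(n)\}/\log n\to\infty$. So $\vartheta\le1/3$ for one of the two primes when $n$ is large.
\end{proof}

\section{Examples}
\label{sec:examples}

In the coordinate $s$ of (\ref{eq:wpmodel}), the sets $S_4,S_5,S_6,S_7$ are defined by
\[
2s+1,\qquad s^2-2s-1,\qquad 3s^2+6s+2,\qquad s^4-10s^3-13s^2-6s-1.
\]
The last polynomial is congruent to $(s^2+s+1)^2$ modulo $2$. This reflects the two labels of level $7$ and the ramification index $2$ in Proposition~\ref{prop:ramwp}(i).

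In the Legendre family we have $T_3=\{-4\pm4\sqrt2\}$. In fact $\sqrt2\in\IQ(\lambda)$ for all $\lambda\in T_n$ with $n$ odd. To see this, write $P_\lambda=2R$ with $R$ a multiple of $P_\lambda$, and put $x=x(R)\in\IQ(\lambda)$. The duplication formula gives
\[
2=\frac{x(2R)}{x(2R)-1}=\left(\frac{x^2-\lambda}{x^2-2x+\lambda}\right)^2.
\]
So Theorem~\ref{thm:legendre}(ii) fails over $\IQ(\sqrt2)$.

A typical order left open by Theorem~\ref{thm:legendre}(iii) is $n=4(2^r-1)$. Here $k=2$ and $\vartheta$ tends to $1$, so (\ref{eq:step2}) carries no information and only (\ref{eq:step1}) remains. Our method also says nothing about a section whose torsion values have no supersingular reduction.

\appendix

\section{Some Facts about Adelic Divisors}
\label{app:adelic}

Our references are the papers of Zhang~\cite{Zhang}, Chambert-Loir~\cite{CL}, and Chambert-Loir and Thuillier~\cite{CLT}.

\subsection{Intersection Numbers}

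Let $X$ be a smooth projective curve over $\IQ$. An \emph{adelic divisor} $\ov D$ consists of a divisor $D$ with rational coefficients and a continuous, Galois invariant Green function $g_v$ for $D$ on each $X_v$. For all but finitely many $v$, the function $g_v$ must come from a fixed model. All adelic divisors in this paper are differences of semipositive ones. The curvature $\omega_v=dd^cg_v+\delta_D$ is then a signed measure. A \emph{model function} is a continuous function on $X_v$, for finite $v$, that factors through the retraction to the skeleton of a semistable model and is piecewise affine there with rational data.

The height $h_{\ov D}(x)$ of $x\in X(\IQbar)$ is the average of $\sum_vg_v$ over the conjugates of $x$. If $x$ has multiplicity $\mu$ in $D$, one replaces $g_v$ by the limit of $g_v+\mu\log|\xi|_v$, where $\xi$ is a local parameter at $x$ defined over $\IQ(x)$. The intersection pairing is symmetric and bilinear, and it is multiplied by the degree under pullback. If $D'=\sum_x\mu_x[x]$ as a sum over geometric points, then
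\begin{equation}
\label{eq:intersection}
\ov D\cdot\ov D{}'=\sum_x\mu_x\,h_{\ov D}(x)+\sum_v\int_{X_v}g'_v\,d\omega_v,
\end{equation}
see \cite{CLT}.

The following Hodge Index Theorem is due to Faltings~\cite{Faltings} and Hriljac~\cite{Hriljac}. For adelic divisors see Yuan and Zhang~\cite{YZ}.

\begin{theorem}
\label{thm:hodge}
If $X$ is geometrically connected and $\deg D=0$, then $\ov D{}^2\le0$.
\end{theorem}

\subsection{Heights on the Projective Line}

We call an adelic divisor $\ov H$ on $\IP^1$ \emph{normalized} if it is semipositive, has degree $1$, and satisfies $\ov H{}^2=0$. Its curvatures $\nu_v$ are probability measures, and $h_{\ov H}-h$ is bounded. The basic example is the divisor $\ov H_0$ given by $[\infty]$ and $\log^+|t|_v$, whose height is $h$.

\begin{lemma}
\label{lem:smalldiscs}
Let $\ov H$ be normalized and let $v$ be a place. Then $\int\log^+(\rho/|t-t_0|_v)\,d\nu_v$ tends to $0$ as $\rho\to0$, uniformly in $t_0\in\IC_v$.
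\end{lemma}
\begin{proof}
The measure $\nu_v$ has a potential $V=\log^+|t|_v+\phi$ with $\phi$ continuous on $\IP^1_v$. The integral is the mean of $V$ on the boundary of the disc of radius $\rho$ around $t_0$, minus $V(t_0)$. If $v=\infty$, then $V$ is uniformly continuous on $\IC$. If $v$ is finite, then $\log^+|t|_v$ is constant on discs of radius at most $1$. Moreover, $\phi$ is a uniform limit of model functions, and each of these is constant on all discs of small enough radius.
\end{proof}

The next lemma is a standard consequence of equidistribution, compare Petsche, Szpiro, and Tucker~\cite{PST}.

\begin{lemma}
\label{lem:limit}
Let $\ov H$ be normalized and let $(t_l)$ be a sequence of distinct points with $h_{\ov H}(t_l)=0$. Their Galois orbits equidistribute with respect to $\nu_v$ for each $v$. If $J\in\IQ(t)$ is non-constant and all its poles have height $0$ for $\ov H$, then
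\[
\lim_{l\to\infty}h(J(t_l))=\sum_v\int\log^+|J|_v\,d\nu_v.
\]
\end{lemma}
\begin{proof}
The first claim is the equidistribution theorem \cite{CL,FRL}. Up to a principal divisor, $J^*\ov H_0-(\deg J)\ov H$ is given by continuous functions $\phi_v$, almost all of them zero. So $h(J(t_l))$ tends to $\sum_v\int\phi_v\,d\nu_v$. This sum equals $\ov H\cdot J^*\ov H_0$ as $\ov H{}^2=0$. Now apply (\ref{eq:intersection}).
\end{proof}

\begin{lemma}
\label{lem:dwy}
There is a normalized adelic divisor $\ov H_P$ on the $\lambda$-line whose height vanishes on all $T_n$ and at $0,1,\infty$. For an odd prime $\ell$, the measure $\nu_\ell$ is the Dirac mass at the Gauss point. The measure $\nu_\infty$ is four times the Betti form of $P_\lambda$.
\end{lemma}
\begin{proof}
The rational function $F_i(\lambda)=x(2^iP_\lambda)$ has degree $2\cdot4^{i-1}$. DeMarco, Wang, and Ye~\cite{DWY} proved that the metrics $F_i^*\ov H_0/\deg F_i$, formed with the natural integral lifts of the $F_i$, converge uniformly at every place. They also computed the resultants of these lifts, which are powers of $2$ in our case. So the limit $\ov H_P$ is normalized and has the standard metric at all odd primes. Its height is $\lim_i h(F_i(\lambda))/\deg F_i$. This vanishes on $T_n$. It vanishes at $\infty$ as $F_i(\infty)=\infty$. At $\lambda=0,1$ the duplication map degenerates to a map of degree $2$, so $h(F_i(\lambda))=O(2^i)$ and the height vanishes again. Finally, $\nu_\infty$ is proportional to the Betti form, which has total mass $1/4$ on the $\lambda$-line, see Section 3~\cite{CDMZ}.
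\end{proof}

\begin{lemma}
\label{lem:dm}
There is a normalized adelic divisor $\ov H_\wp$ on the $j$-line whose height vanishes on $S_n$ for all $n\ge4$.
\end{lemma}
\begin{proof}
The section $P=(0,0)$ of (\ref{eq:wpmodel}) has infinite order, as it has order $3$ at $t=0$ but not generically. By Theorem 1.1~\cite{DM}, the local N\'eron heights of $P$ on the fibers define a semipositive adelic divisor on the $t$-line. It has positive degree and self-intersection $0$, and its height is the N\'eron--Tate height of $P$ on the fiber. The local heights depend only on the isomorphism class of the fiber with its point, hence only on $t^3$. So the divisor descends to the $j$-line, and we divide it by its degree.
\end{proof}

\end{document}
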